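\documentclass{article}

\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\par\noindent\emph{#1.}\ }{\hfill$\Box$\par\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\rk}{rk}

\title{Prime factors of subset sums and the rank of triple sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the sumset of three sets of $n$ positive integers generates a
multiplicative group of rank at least $cn/\log n$, which is tight up to the
constant. We deduce that, for large $n$, the subset sums of any $n$ distinct
positive integers involve at least as many primes as those of
$\{1,\ldots,n\}$. In particular one of these sums has a prime factor of size
at least $(\frac12-o(1))n^2$. This proves a conjecture of Erd\H{o}s,
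S\'ark\"ozy and Stewart from 1994, with the best possible constant.
\end{abstract}

\section{Introduction}

A set with additive structure is expected to be complicated multiplicatively,
and a classical way to measure this is to count the primes dividing its
elements. For a finite set $X$ of positive integers, let $\omega(X)$ be the
number of primes that divide some element of $X$, let $P(X)$ be the largest of
them, and let $\rk(X)$ be the rank of the multiplicative group generated by
$X$. Thus $\rk(X)\le\omega(X)\le\pi(P(X))$. We write $\Sigma^*(A)$ for the set
of sums of the nonempty subsets of $A$, and $\Sigma(A)=\Sigma^*(A)\cup\{0\}$.

If $A$ is a set of $n$ positive integers then, by the pigeonhole principle,
every prime $p\le n$ divides an element of $\Sigma^*(A)$. Erd\H{o}s,
S\'ark\"ozy and Stewart \cite{ESS} conjectured that $P(\Sigma^*(A))/n$ tends to
infinity with $n$, and, more strongly, that $P(\Sigma^*(A))>cn^2$ for an
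absolute constant $c>0$. Both statements appear as open problems in the recent
paper of Croot, Mao and Yip \cite[Conjectures 2.9 and 2.10]{CMY}. The partial
results in these two papers depend on the size of the elements. For example,
they give the quadratic bound when $n\ge C\log\max A$. We prove both
conjectures in the following exact form.

\begin{theorem}\label{main}
There is an $n_0$ such that every set $A$ of $n\ge n_0$ positive integers
satisfies
\[
\omega(\Sigma^*(A))\ge\pi\left(\frac{n(n+1)}2\right).
\]
Consequently $P(\Sigma^*(A))$ is at least the largest prime not exceeding
$n(n+1)/2$.
\end{theorem}

Both bounds are attained by $A=\{1,\ldots,n\}$. The main step is a rank bound
for arbitrary sumsets with three summands, which the same set shows to be tight
up to the constant.

\begin{theorem}\label{triple}
There is an absolute constant $c>0$ such that if $A_1,A_2,A_3$ are finite sets
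of positive integers, each with at least $n\ge2$ elements, then
\[
\rk(A_1+A_2+A_3)\ge\frac{cn}{\log n}.
\]
\end{theorem}

As far as we know, the best earlier bounds, even for $\omega$, are of order
$\log n$ in general and of order $\sqrt n$ when the three sets coincide. They
are discussed in Section 5.

Alon and Solymosi \cite{AS} showed that
a multiplicative group of small rank contains no large set $A+A$. They view the
sumset as a matrix of rank two and control its entries by expressing every row
in a fixed basis. They then apply entrywise a function that separates the
diagonal from the other entries. Both steps have analogues in our proof. The entrywise function is
a truncated logarithm, applied to the rank two matrices of differences $(a-a')$.
The basis is chosen among the rows of the matrix of $p$-adic valuations of the
sums.

The arithmetic input is different. In \cite{AS} it is the Subspace Theorem, and
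counting the solutions of unit equations cannot give a polynomial bound, since
their number can be superpolynomial in the rank \cite{EST}. We show instead that
a prime power is usually less likely to divide a sum of three terms than to
divide a difference. Comparing the divisors of sums with those of differences is
an old idea, which goes back to Erd\H{o}s and Tur\'an \cite{ET} and to
Gallagher's larger sieve \cite{Ga}. What matters here is the constant factor
gained from the third summand.

Section 2 collects the tools. Theorem \ref{triple} is proved in Section 3, and
it already implies the two conjectures. In Section 4 we obtain the exact bound
of Theorem \ref{main}. Further applications are given in Section 5, and some
remarks and questions in Section 6.

\section{The main tools}

The letter $p$ always denotes a prime and $q>1$ a prime power. Logarithms are
natural, $\log^+t=\max(\log t,0)$, and $\Lambda$ is the von Mangoldt function,
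so that $\log t=\sum_{q\mid t}\Lambda(q)$.

In this section and the next, $A_1,A_2,A_3$ are finite sets of positive integers
with at least $n\ge6$ elements each. We choose $a_j,a_j'\in A_j$ uniformly and
independently, and put $x=a_1+a_2+a_3$.

\begin{enumerate}
\item The rank of matrices with dominant entries.

Matrices with a dominant diagonal have high rank, see \cite{Al}. We need a
variant in which the large entries of a row may be spread over several columns.
Its proof is the maximal volume argument behind Auerbach's lemma.

\begin{lemma}\label{rank}
Let $B=(b_{ik})$ be a real matrix with no zero row, and put
$\lambda_k=\max_i\big(|b_{ik}|/\sum_\ell|b_{i\ell}|\big)$. Then
$\sum_k\lambda_k\le \operatorname{rank}(B)$.
\end{lemma}

\begin{proof}
Scale every row to have $\ell_1$-norm one, and let $d$ be the rank. Choose rows
$i_1,\ldots,i_d$ spanning a parallelepiped of maximal $d$-dimensional volume. By
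Cramer's rule every row is a linear combination of these, with coefficients in
$[-1,1]$. Hence $\lambda_k\le|b_{i_1k}|+\cdots+|b_{i_dk}|$, and we sum over $k$.
\end{proof}

\item Sums and differences modulo a prime power.

Define
\[
\kappa_j(q)=\Pr(q\mid a_j-a_j'),\qquad
\kappa(q)=\frac13\sum_{j=1}^3\kappa_j(q),\qquad
\rho(q)=\Pr(q\mid x),
\]
with $\kappa_j(1)=\kappa(1)=1$, and let $\gamma(q)=\kappa(q)-\rho(q)$. For each
$j$, the most popular residue class of $A_j$ modulo $q$ has probability at least
$\rho(q)$. Also, the inequality $uv\le(u^2+v^2)/2$ gives, for $i\ne\ell$ and
every $t$,
\begin{equation}\label{cs}
\Pr(a_i+a_\ell\equiv t \bmod q)\le\frac{\kappa_i(q)+\kappa_\ell(q)}2 .
\end{equation}
The proof of part (b) below is a form of the level set argument of Hal\'asz
\cite{Ha}.

\begin{lemma}\label{local}
Let $q$ be a power of $p$. Then $\gamma(q)\ge0$, and the following hold.

{\rm(a)} If $\rho(q)\ge3/4$ then $1-\kappa(q)\le6\gamma(q)$ and
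$1-\rho(q)\le7\gamma(q)$.

{\rm(b)} If $\rho(q)<3/4$ then $\kappa(q)\le\kappa(q/p)/p+192\gamma(q)$.
\end{lemma}

\begin{proof}
For $\xi\in\Z/q\Z$ put $f_j(\xi)=|\E e^{2\pi i\xi a_j/q}|$. Then
$\kappa_j(q)=\frac1q\sum_\xi f_j^2$ and
\[
\rho(q)\le\frac1q\sum_\xi f_1f_2f_3\le\frac1{3q}\sum_j\sum_\xi f_j^3 .
\]
Therefore
\[
\gamma(q)\ge\frac{\gamma_1+\gamma_2+\gamma_3}3,\qquad\text{where}\quad
\gamma_j=\frac1q\sum_\xi f_j^2(1-f_j)\ge0 .
\]

(a) Each $A_j$ has a residue class of probability at least $3/4$, so
$f_j\ge1/2$ everywhere. Then $f_j^2(1-f_j)\ge(1-f_j^2)/6$, and so
$\gamma_j\ge(1-\kappa_j(q))/6$. This gives the first inequality, and the second
follows by adding $\gamma(q)$.

(b) By (\ref{cs}) we have $\gamma(q)\ge(\kappa_j(q)-\rho(q))/3$ for each $j$. If
some $\kappa_j(q)\ge7/8$, then $\gamma(q)\ge1/24$ and the claim is trivial. So
assume that $\kappa_j(q)<7/8$ for all $j$, and fix $j$. The function
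\[
\nu(\xi)=\big(1-f_j(\xi)^2\big)^{1/2}
=\big(2\,\E\sin^2(\pi\xi(a_j-a_j')/q)\big)^{1/2}
\]
is even, and it is subadditive by Minkowski's inequality. Let
\[
T=\{\xi:\nu(\xi)^2\le1/32\},\qquad S=\sum_{\xi\notin T}f_j(\xi)^2 .
\]
Outside $T$ we have $1-f_j\ge1/64$, so $S\le64q\gamma_j$.

Suppose that $T$ contains a generator of $\Z/q\Z$. We have $f_j^2\ge7/8$ on
$T+T$, while the mean of $f_j^2$ is less than $7/8$. Hence $T+T$ is not the whole
group. It is therefore not invariant under adding the generator, and there is an
$h\in(T+T+T)\setminus(T+T)$. As $T=-T$, the set $h+T$ is disjoint from $T$. On
$h+T$ we have $\nu^2\le16/32$, that is, $f_j^2\ge1/2$. Thus $|T|\le2S$.

Whether or not $T$ contains a generator, it follows that the sum of $f_j^2$ over
all generators is at most $3S\le192q\gamma_j$. The remaining $\xi$ are the
multiples of $p$, and they contribute $(q/p)\kappa_j(q/p)$. Hence
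$\kappa_j(q)\le\kappa_j(q/p)/p+192\gamma_j$, and we average over $j$.
\end{proof}

\item Sums and differences on the real line.

Let $F_j(t)=\Pr(a_j\le t)$, and let $Y$ be the least $t$ with
$\max_jF_j(t)>1/n$. Note that $\Pr(a_j<Y)\le1/n$ for every $j$. Put
\[
D=\frac13\sum_{j=1}^3\E\big(\log|a_j-a_j'|\ \big|\ a_j\ne a_j'\big).
\]

\begin{lemma}\label{real}
We have $D\le\E\log\max(x,Y)$.
\end{lemma}

\begin{proof}
Let $G_j(t)=\Pr(|a_j-a_j'|\le t\mid a_j\ne a_j')$. By stochastic domination it
suffices to show that $\Pr(x\le t)\le(G_1+G_2+G_3)/3$ for every $t\ge Y$, where
we omit the argument $t$. Clearly $\Pr(x\le t)\le F_1F_2F_3$. If exactly
$s\ge2$ elements of $A_j$ are at most $t$, then
\[
G_j\ge\frac{s(s-1)}{|A_j|(|A_j|-1)}\ge\max\big(F_j^3,\,F_j^2/2\big),
\]
since $s^2/(s-1)$ is increasing for $s\ge 2$. If this applies to all three sets,
we finish by the inequality of arithmetic and geometric means. Otherwise some
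$F_i$ is at most $1/n$. The largest of the three values, say $F_1$, exceeds
$1/n$, so $A_1$ has at least two elements up to $t$. Then
$F_1F_2F_3\le F_1^2/n\le G_1/3$.
\end{proof}

\item Two results on subset sums.

These are needed only for the exact bound in Section 4. The first is
Balandraud's solution \cite{Ba} of a conjecture of Selfridge, and the second is
due to Szemer\'edi and Vu \cite{SV}.

\begin{theorem}\label{Bal}
If $k(k+1)/2\ge p$, then any $k$ distinct elements of $\Z/p\Z$ have a nonempty
subset with sum zero.
\end{theorem}

\begin{theorem}\label{SzV}
There is an absolute constant $C$ such that if $B\subseteq\{1,\ldots,\ell\}$ and
$|B|\ge C\sqrt\ell$, then $\Sigma(B)$ contains an arithmetic progression of
length $\ell$.
\end{theorem}
\end{enumerate}

\section{Proof of Theorem \ref{triple}}

Here is the plan. We write the average of $\log x$ as a sum over prime powers,
and call a prime power rare if it divides only an $O(1/n)$ fraction of the
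differences. By Lemma \ref{local}, the other prime powers contribute noticeably
more to the differences than to the sums, apart from a contribution of about
$\log n$ which uniformly distributed sets would also have. But by Lemma
\ref{real} the differences are not larger than the sums. Hence rare prime powers
must account for a part of a typical sum. They give dominant entries in the
matrix of valuations, and Lemma \ref{rank} shows that its rank is large.

\medskip

Let $r=\rk(A_1+A_2+A_3)$. Let $K\ge1560$ be an absolute constant, to be fixed at
the end. All implied constants in this section are absolute and independent of
$K$. As $r\ge1$, we may assume that $n$ is large, in particular that $n\ge4K$.
Put
\[
\delta=K/n,\qquad \theta=\delta(r+1).
\]

\subsection{Frequent and rare prime powers}

Let $g$ be the positive integer such that $q\mid g$ if and only if
$\rho(q)\ge3/4$. It plays the role of a common divisor of the sums. Write
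$x/g=U/W$ in lowest terms.

Call $q$ \emph{frequent} if $\kappa(q)>2\delta$, and \emph{rare} otherwise. The
set $Q$ of frequent prime powers is finite, since $\kappa(q)\le1/n$ for all large
$q$. It contains every $q$ dividing $g$. For each $p$, the frequent powers of $p$
form an initial segment of $p,p^2,\ldots$. Let $Q'=\{q\in Q:q\nmid g\}$ and define
\[
\Gamma=\sum_{q\in Q}\Lambda(q)\gamma(q),\qquad
R=\sum_{q\notin Q}\Lambda(q)\rho(q),\qquad
M=\E\log U=\sum_{q\nmid g}\Lambda(q)\rho(q).
\]
By Lemma \ref{local}(a),
\begin{equation}\label{den}
\E\log W=\sum_{q\mid g}\Lambda(q)(1-\rho(q))\le7\Gamma .
\end{equation}

For $q\nmid g$ let $q^*=q/\gcd(q,g)$ and $\eta(q)=\max(\kappa(q)-1/q^*,0)$. Set
$\eta=0$ on the divisors of $g$, including $1$. If $q\nmid g$ is a power of $p$,
then Lemma \ref{local}(b) gives $\eta(q)\le\eta(q/p)/2+192\gamma(q)$. Summing
over the frequent powers of each prime, we get
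\[
\sum_{q\in Q'}\Lambda(q)\eta(q)\le384\Gamma .
\]
Every $q\in Q'$ satisfies either $q^*\le1/\delta$ or
$\eta(q)>\kappa(q)/2>\delta$. The map $q\mapsto q^*$ is injective and preserves
$\Lambda$. Chebyshev's bound $\sum_{q\le t}\Lambda(q)\le2t$ therefore gives
\begin{equation}\label{count}
\sum_{q\in Q'}\Lambda(q)\le\frac{2+384\Gamma}{\delta}.
\end{equation}
In the same way, Mertens' estimate $\sum_{q\le t}\Lambda(q)/q=\log t+O(1)$ gives
\begin{equation}\label{upper}
M\le\sum_{q\in Q'}\Lambda(q)\kappa(q)+R\le\log\frac nK+O(1)+768\Gamma+R .
\end{equation}

We also need a lower bound for $M$. The sum $x$ takes each value with
probability at most $1/n$, and there are at most $2t$ pairs of positive integers
with $UW^2\le t$. Hence $\Pr(UW^2\le t)\le2t/n$, and integration gives
$\E\log(UW^2)\ge\log(n/2)-1$. By (\ref{den}),
\begin{equation}\label{lower}
M\ge\log n-2-14\Gamma .
\end{equation}

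\subsection{The matrices of differences}

Apply the function
\[
\varphi(t)=\sum_{q\in Q,\ q\mid t}\Lambda(q)
\]
to every entry of the matrix $(a-a')_{a,a'\in A_j}$. The resulting off-diagonal
entries are at most $\log|a-a'|$, while every diagonal entry equals
$\sum_{q\in Q}\Lambda(q)$. The mean of all entries is
$\sum_{q\in Q}\Lambda(q)\kappa_j(q)$. Consequently the mean of the off-diagonal
entries is
\[
\sum_{q\in Q}\Lambda(q)\left(\kappa_j(q)-\frac{1-\kappa_j(q)}{|A_j|-1}\right).
\]
Averaging over $j$ we obtain
\[
\sum_{q\in Q}\Lambda(q)\kappa(q)\le D+\frac1{n-1}\sum_{q\in Q}\Lambda(q)(1-\kappa(q)).
\]
In the last sum, the divisors of $g$ contribute at most $6\Gamma$ by Lemma
\ref{local}(a), and the other terms are bounded by (\ref{count}). So the last
term on the right is at most $(4+780\Gamma)/K\le1+\Gamma/2$. The left side equals
$\Gamma+\E\log x-R$. Together with Lemma \ref{real} this gives
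\begin{equation}\label{gain}
\Gamma\le2+2R+2\,\E\log^+(Y/x).
\end{equation}

\subsection{The matrix of valuations}

Put $H=2+3M+42\Gamma$. The next lemma lets us bound the right side of
(\ref{gain}) even if the elements of the sets have very different sizes.

\begin{lemma}\label{event}
Let $\mathcal E$ be an event with $\Pr(\mathcal E\mid a_j=a)\le\beta$ for every
$j$ and every $a\in A_j$. Then $\E\big(1_{\mathcal E}\log(UW)\big)\le\beta H$.
\end{lemma}

\begin{proof}
For $q\mid g$ let $t_j(q)$ be the most popular residue class of $A_j$ modulo $q$.
It has probability at least $\rho(q)\ge3/4$. Since $(3/4)^3+3/4>1$, there is a
triple that lies in these three classes and has sum divisible by $q$. Hence
$t_1(q)+t_2(q)+t_3(q)\equiv0 \pmod q$. Let $w_j(a)$ be the sum of $\Lambda(q)$
over all $q\mid g$ with $a\not\equiv t_j(q)\pmod q$. Then
$\log W\le\sum_jw_j(a_j)$, and $\E w_j(a_j)\le7\Gamma$ by (\ref{den}). Therefore
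\[
\log(UW)=\log(x/g)+2\log W\le\log3+\sum_{j=1}^3\big(\log^+(a_j/g)+2w_j(a_j)\big).
\]
As $a_j/g\le U$, the mean of $\log^+(a_j/g)$ is at most $M$. Every term on the
right is nonnegative and depends on at most one of the $a_j$. Multiply by
$1_{\mathcal E}$ and take expectations, conditioning on that variable.
\end{proof}

Consider the matrix whose rows are indexed by the sums $x\ne g$, whose columns
are indexed by the primes dividing some sum, and whose entries are
$v_p(x/g)\log p$. Here $v_p$ is the $p$-adic valuation. The rank of this matrix
is at most $r+1$, and the row of $x$ has $\ell_1$-norm $\log(UW)$. By Lemma
\ref{rank} there are numbers $\lambda_p\ge0$ such that
\[
\sum_p\lambda_p\le r+1,\qquad |v_p(x/g)|\log p\le\lambda_p\log(UW)
\quad\text{for all $x$ and $p$.}
\]
Let $q_p$ be the smallest rare power of $p$. No rare power of $p$ divides $x$
unless $q_p\mid x$. In that case at most $v_p(x/g)$ of them do, because
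$q_p\nmid g$. By (\ref{cs}), the event $q_p\mid x$ satisfies the assumption of
Lemma \ref{event} with $\beta=3\delta$, since
$\kappa_i(q_p)+\kappa_\ell(q_p)\le3\kappa(q_p)\le6\delta$. Thus
\begin{equation}\label{rare}
R\le\sum_p\lambda_p\,\E\big(1_{q_p\mid x}\log(UW)\big)\le3\theta H .
\end{equation}

The event $x<Y$ satisfies the assumption of Lemma \ref{event} with
$\beta=n^{-2}$. In particular $\Pr(x\ge Y)\ge1/2$, and as $U\ge\max(x/g,1)$ this
implies $\log^+(Y/g)\le2M$. Since $\log(Y/x)\le\log^+(Y/g)+\log(UW)$, we get
\[
\E\log^+(Y/x)\le\frac{2M+H}{n^2}\le\theta H .
\]
Substituting this and (\ref{rare}) in (\ref{gain}) gives
\begin{equation}\label{gain2}
\Gamma\le2+8\theta H .
\end{equation}

\subsection{Completing the proof}

By (\ref{upper}), (\ref{rare}) and (\ref{gain2}) we have
$H\le3\log n+O(1+\theta H)$. Hence there is an absolute constant $\theta_0>0$
such that $H=O(\log n)$ whenever $\theta\le\theta_0$. In that case the same three
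inequalities give
\begin{equation}\label{final}
\Gamma=O(1+\theta\log n),\qquad M\le\log\frac nK+O(1+\theta\log n).
\end{equation}
Comparing with (\ref{lower}) we find that $\log K=O(1+\theta\log n)$. Now fix $K$
so large that this forces $\theta\log n\ge1$. If instead $\theta>\theta_0$, then
$\theta\log n\ge1$ holds for all large $n$ as well. In both cases
\[
r+1\ge\frac n{K\log n},
\]
and Theorem \ref{triple} follows. \hfill$\Box$

\medskip

If $g=1$ then $M=\E\log x$, so (\ref{final}) also yields the following.

\begin{corollary}\label{small}
For every $b>0$ there are $b'$ and $n_1$ with the following property. If
$n\ge n_1$, $\rk(A_1+A_2+A_3)\le bn/\log n$, and $\Pr(p\mid x)<3/4$ for every
prime $p$, then $\E\log x\le\log n+b'$.
\end{corollary}

\section{The exact bound}

Any $k$ distinct positive integers have at least $k(k+1)/2$ nonzero subset sums.
Indeed, adding the $i$-th smallest element creates at least $i$ sums larger than
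all previous ones. Now let $|A|=n$ be large, and split $A$ into three parts
$B_1,B_2,B_3$ of nearly equal size. The sets $A_j=\Sigma^*(B_j)$ have at least
$m=\lfloor n^2/20\rfloor$ elements each, and $A_1+A_2+A_3\subseteq\Sigma^*(A)$.
Theorem \ref{triple} gives $\omega(\Sigma^*(A))\ge cm/\log m$. By Chebyshev's
estimate, $P(\Sigma^*(A))\ge c'n^2$, which is the conjecture of Erd\H{o}s,
S\'ark\"ozy and Stewart.

To get the exact bound we first show that a counterexample must consist of small
numbers, and then use the additive structure of dense sets. Write $N=n(n+1)/2$,
and let $\sigma(B)$ denote the sum of the elements of $B$.

\subsection{Two lemmas}

\begin{lemma}\label{dense}
There is a positive integer $L$ such that for all large $n$, if $|A|=n$,
$\gcd(A)=1$ and $\omega(\Sigma^*(A))\le\pi(N)$, then $\sigma(A)\le Ln^2$.
\end{lemma}

\begin{proof}
Take $B_j$, $A_j$ and $m$ as above, and let $x$ be the random sum. Given a prime
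$p$, choose $b\in A$ not divisible by $p$, say $b\in B_j$. Map each
$s\in\Sigma(B_j)$ to $s+b$ if $s\in\Sigma(B_j\setminus\{b\})$, and to $s-b$
otherwise. This map sends $\Sigma(B_j)$ to itself, is at most two-to-one, and
changes every residue modulo $p$. Hence no residue class contains more than $2/3$
of $\Sigma(B_j)$. Each class therefore contains less than $3/4$ of $A_j$, and
$\Pr(p\mid x)<3/4$.

Since $\pi(N)=O(m/\log m)$, Corollary \ref{small}, with $m$ in place of $n$,
gives $\E\log x\le\log m+O(1)$. From $\Pr(x\le t)\le t/m$ we get
$\E\log^+(m/x)\le1$. The set $\Sigma(B_j)$ is symmetric about $\sigma(B_j)/2$, so
$x\ge\sigma(A)/2$ with probability at least $1/8$. Thus
\begin{equation}\label{sum}
\frac18\log\frac{\sigma(A)}{2m}\le\E\log^+\frac xm\le\E\log x-\log m+1,
\end{equation}
and the right side is bounded by an absolute constant.
\end{proof}

The next lemma follows from Theorem \ref{SzV} by a standard reduction of the
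common difference.

\begin{lemma}\label{AP}
Fix $L$ and $0<\varepsilon<1$, and let $n$ be large. If $B$ is a set of $n-1$
positive integers with $\sigma(B)\le Ln^2$, then $\Sigma(B)$ contains an
arithmetic progression with at least $(1-\varepsilon)N+1$ terms.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $L$ and $\varepsilon$. Discard the elements
larger than $n^{3/2}$, of which there are at most $L\sqrt n$. Apply Theorem
\ref{SzV} to any $\lfloor\varepsilon n/4\rfloor$ of the others, with $\ell$ a
small constant times $n^2$. Their subset sums contain a progression
$\{s,s+d,\ldots,s+\Delta\}$ with at least $c_1n^2$ terms, where $c_1>0$. As
$\Delta\le Ln^2$, we have $d=O(1)$.

Suppose that at least $d^2$ of the unused elements are not divisible by $d$. Then
$d$ of them lie in the same nonzero class $t$ modulo $d$. Their partial sums are
at most $dn^{3/2}$, and modulo $d$ they represent all multiples of
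$d'=\gcd(t,d)<d$. Adding these partial sums to the progression, we obtain every
integer in $[s+dn^{3/2},s+\Delta]$ that is congruent to $s$ modulo $d'$. We have
thus reduced the difference, using $O(1)$ new elements and decreasing $\Delta$ by
$O(n^{3/2})$.

After $O(1)$ such steps we reach a progression with difference $d$ and
$\Delta>n^{3/2}$, such that at least $(1-\varepsilon/3)n$ unused elements are
multiples of $d$. Adding such an element $a$ lengthens the progression by $a/d$
terms, since $a\le\Delta$. The numbers $a/d$ are distinct positive integers, so
their sum is at least $(1-\varepsilon/3)^2n^2/2\ge(1-\varepsilon)N+1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Call a prime \emph{good} if it divides an element of $\Sigma^*(A)$. Suppose that
$n$ is large and there are fewer than $\pi(N)$ good primes. Dividing $A$ by its
greatest common divisor creates no new good primes, so we may assume that
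$\gcd(A)=1$. By Lemma \ref{dense}, $\sigma(A)\le Ln^2$. In particular at least
$0.9n$ elements of $A$ are at most $10Ln$.

We first check that every prime $p\le N/2$ is good. For $p\le n$ this is the
pigeonhole principle. For $n<p\le10Ln$ the elements just mentioned occupy at
least $0.09n/L$ residue classes modulo $p$. For $10Ln<p\le N/2$ they occupy at
least $0.9n$ classes. In both cases Theorem \ref{Bal} applies.

Let $k$ be the number of elements of $A$ larger than $N/2$, so that $k\le4L$. The
other $n-k$ elements are distinct modulo every prime $p>N/2$. By Theorem
\ref{Bal}, every prime up to $(n-k)(n-k+1)/2\ge N-kn$ is good. If $k=0$, this is
already a contradiction. Otherwise at most $4Ln$ primes up to $N$ fail to be
good, and it suffices to find more than $4Ln$ good primes larger than $N$.

Choose $b\in A$ with $b>N/2$, and apply Lemma \ref{AP} to $A\setminus\{b\}$ with
$\varepsilon=1/(12L)$. Adding $b$, we see that $\Sigma^*(A)$ contains a
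progression
\[
\{t+dz:0\le z\le Z\},\qquad t>N/2,\quad Z\ge(1-\varepsilon)N .
\]
Since $dZ\le Ln^2\le2LN$, we have $d\le3L$. Divide the progression by
$h=\gcd(t,d)$. The quotients are all the members of a reduced residue class
modulo $d/h$ in an interval of length at least $(1-\varepsilon)N$, and this
interval is contained in $[1,2LN]$. If $d/h\ge2$, its upper end is at least $2Z$.
If $d=h$, its upper end is at least $N/(6L)+Z$. In both cases the upper end is at
least $(1+\varepsilon)N$.

The interval therefore has a subinterval of length $\varepsilon N$ inside
$[N,2LN]$. By the prime number theorem for arithmetic progressions with moduli at
most $3L$, at least $c_LN/\log N$ of the quotients are primes larger than $N$,
where $c_L>0$. All of them are good, and for large $n$ their number exceeds
$4Ln$. This contradiction proves the first assertion. The second follows, as the
largest of $\pi(N)$ distinct primes is at least the largest prime up to $N$.
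\hfill$\Box$

\section{Applications}

\subsection{The Erd\H{o}s--Tur\'an problem with three summands}

In 1934 Erd\H{o}s and Tur\'an \cite{ET} proved that the pairwise sums of $n$
positive integers involve at least $c\log n$ primes. Gy\H{o}ry, Stewart and
Tijdeman \cite{GST} extended this to sums from two different sets. To our
knowledge the best current bound for a single set is of order $\sqrt n$. It comes
from the machine-generated solution of Erd\H{o}s Problem 126 (see \cite{AB}),
which also compares the divisors of sums with those of differences. Fixing one
summand transfers these bounds to sums of three terms. The set $\{1,\ldots,n\}$
shows that one cannot go beyond order $n/\log n$, and for three summands we can
now match this example.

\begin{corollary}\label{smooth}
Let $A_1,A_2,A_3$ be finite sets of positive integers, each with at least $n\ge2$
elements. Then
\[
\omega(A_1+A_2+A_3)\ge\frac{cn}{\log n}\qquad\text{and}\qquad
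P(A_1+A_2+A_3)\ge cn,
\]
where $c>0$ is absolute. The same holds for the sums of three distinct elements
of a single set of size $n\ge6$.
\end{corollary}

\begin{proof}
Use Theorem \ref{triple}, the inequalities $\rk\le\omega\le\pi(P)$, and
Chebyshev's estimate. For the last statement, split the set into three nearly
equal parts.
\end{proof}

\subsection{Hilbert cubes in smooth numbers}

An integer is $y$-smooth if it has no prime factor larger than $y$. Croot, Mao
and Yip \cite{CMY} studied Hilbert cubes $a_0+\Sigma^*(A)$ consisting of
$y$-smooth numbers. They proved that $|A|=O(\sqrt y)$ if $y\ge(\log\max A)^2$,
and obtained weaker bounds when $y$ is a smaller power of $\log\max A$. No such
assumption is needed.

\begin{corollary}
Let $y\ge2$, let $a_0\ge0$ be an integer, and let $A$ be a multiset of $n$
positive integers such that every element of $a_0+\Sigma^*(A)$ is $y$-smooth.
Then $n=O(y)$. If the elements of $A$ are distinct, then $n=O(\sqrt y)$. If all
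$2^n$ subset sums are distinct, then $n\le3\log_2y+O(1)$. The implied constants
are absolute.
\end{corollary}

\begin{proof}
We may assume that $n\ge6$. Split $A$ into parts $B_1,B_2,B_3$ of size at least
$k=\lfloor n/3\rfloor$. In the three cases, each $\Sigma^*(B_j)$ has at least
$k$, $k(k+1)/2$ and $2^k-1$ elements, respectively. Apply Corollary \ref{smooth}
to $a_0+\Sigma^*(B_1)$, $\Sigma^*(B_2)$ and $\Sigma^*(B_3)$.
\end{proof}

The first two bounds are tight up to the constants, as shown by $a_0=0$ and
$A=\{1,\ldots,1\}$ or $A=\{1,\ldots,n\}$.

\section{Concluding remarks and open problems}

\begin{itemize}
\item
The logarithm in Theorem \ref{triple} is caused by sets of small numbers. If
$M\ge2\log n$ and $n$ is large, then (\ref{final}) shows that $\theta$ is bounded
below by a positive constant, so the rank is at least $cn$. Combining this with
(\ref{sum}), we see that if $|A|=n$ is large, $\gcd(A)=1$ and
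$\sigma(A)\ge n^{20}$, then $\rk(\Sigma^*(A))\ge cn^2$.

\item
It would be very interesting to know whether Theorem \ref{triple} holds with two
summands. Our proof does not show this. The analogue of $\gamma(q)$ vanishes
whenever $A_1$ and $-A_2$ have the same distribution modulo $q$, so Lemma
\ref{local} has no counterpart.

\item
Lemma \ref{local}(b) relies on the fact that $\Z/q\Z$ has few subgroups, and some
property of this kind is necessary. The $p^2$ polynomials of degree at most one
over $\mathbb F_p$ are closed under addition, yet the nonzero ones generate a
multiplicative group of rank only $p$. It is natural to ask whether Theorem
\ref{triple} extends to the nonzero sums of sets of complex numbers, which is the
setting of \cite{AS}.

\item
We made no attempt to estimate the threshold $n_0$ in Theorem \ref{main}. Does
the inequality $\omega(\Sigma^*(A))\ge\pi(n(n+1)/2)$ hold for every $n$?
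\end{itemize}

\end{document}
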